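\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
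\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Infinitely many elliptic curves with $17$-torsion in $\Sha$]{Infinitely many elliptic curves over $\QQ$ with $17$-torsion in their Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are infinitely many elliptic curves over $\QQ$ whose Tate--Shafarevich groups contain $(\ZZ/17\ZZ)^2$. This follows from a visibility theorem with no hypothesis on Mordell--Weil ranks. Suppose that an abelian variety $A/\QQ$ with real multiplication is congruent modulo $p\geq5$ to an elliptic curve, and that the congruence fails modulo $p^2$ at one prime of a specified kind. Under mild local conditions we show that infinitely many quadratic twists of $A$ have a visible subgroup $(\ZZ/p\ZZ)^2$ in their Tate--Shafarevich groups. The proof computes the Cassels--Tate pairing along Mestre's family of twists of rank at least two. Finally we show that for $p=5$ a suitable elliptic curve exists whenever the residual representation of $A$ is surjective.
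\end{abstract}

\maketitle

\section{Introduction}
For an abelian variety $A$ over a number field $K$ we write
\[ \Sha(A/K)=\ker\Big(H^1(K,A)\to\prod_v H^1(K_v,A)\Big) \]
for its Tate--Shafarevich group, and $A^D$ for its quadratic twist by $D\in K^\times$. Our main application is the following.

\begin{theorem}\label{thm:17}
Let $A/\QQ$ be the elliptic curve $y^2+xy=x^3-8x+27$ of conductor $3675$. For infinitely many squarefree integers $D$ the group $\Sha(A^D/\QQ)$ has a subgroup isomorphic to $(\ZZ/17\ZZ)^2$ which is visible in an abelian surface.
\end{theorem}

As far as we know, this is the first infinite family of elliptic curves over $\QQ$ with $\Sha[p]\neq0$ for a fixed prime $p>13$. Work of Cassels~\cite{Ca}, B\"olling~\cite{Bo}, Fisher~\cite{F57} and Matsuno~\cite{Ma} gives such families (indeed with $\Sha[p]$ unbounded) for $p=2,3,5,7,13$. These constructions use rational $p$-isogenies, and are confined to the primes for which $X_0(p)$ has genus $0$; see \cite[Section~1]{BC} for a recent account. Shnidman--Weiss~\cite{SW} and Flynn--Shnidman~\cite{FS} treat every $p$, again using isogenies, but in dimension growing with $p$. Bhargava--Klagsbrun--Lemke Oliver--Shnidman~\cite{BKLS} conjecture that $\Sha(A^D/\QQ)[p]\ne0$ for a positive proportion of $D$, for every $A$ and $p$.

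When there is no isogeny one can use the visibility method of Cremona--Mazur~\cite{CM} and Agashe--Stein~\cite{AS}, which transports rational points from one abelian variety to the Tate--Shafarevich group of a congruent one. In this way Frengley--Laird~\cite{FL} recently found abelian surfaces with elements of orders $5$, $7$, $11$ and $13$. To see that the transported classes are non-zero one bounds the rank of the second variety. This is feasible in a single example but difficult in a family, because the twists for which the first variety has enough points are sparse. For instance, Shiga~\cite{Sh} obtains an infinite family of visible classes of order $3$ by assuming a case of Bunyakovsky's conjecture. We avoid rank bounds altogether.

\begin{remark}
We do not settle whether infinitely many primes divide the orders of Tate--Shafarevich groups of elliptic curves over $\QQ$. Our method needs a congruence, and Fisher~\cite[Conjecture~1.1]{F17} conjectures that non-isogenous elliptic curves over $\QQ$ are never $p$-congruent for $p>17$. So $17$ should be the largest prime which the method reaches in dimension $1$.
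\end{remark}

\begin{defn}\label{def:rm}
Let $p\geq5$ be a prime. An \emph{RM pair} $(A,\fp)$ at $p$ consists of an abelian variety $A/\QQ$ with a polarisation $\lambda$ of degree coprime to $p$, an order $\cO\subset\End_\QQ(A)$ in a totally real field of degree $\dim A$ on which the Rosati involution is trivial, and a prime $\fp\subset\cO$ above $p$ with completion $\cO_\fp=\ZZ_p$.
\end{defn}

Every elliptic curve gives an RM pair with $\fp=(p)$. For a prime $q\ne p$ of good reduction, $a_q(A)\in\ZZ_p$ denotes the trace of Frobenius on the $\fp$-adic Tate module. We write $c_\ell$ for the Tamagawa number at $\ell$.

Let $E/\QQ$ be an elliptic curve and let $\psi\colon E[p]\to A[\fp]$ be an isomorphism of $G_\QQ$-modules. Let $Z$ be the quotient of $A\times E$ by the graph of $\psi$. A class in $H^1(\QQ,A^D)$ is \emph{made visible by $\psi$} if it vanishes in $H^1(\QQ,Z^D)$. Theorem~\ref{thm:17} is a special case of the following criterion.

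\begin{theorem}\label{thm:main}
Let $(A,\fp)$ be an RM pair at $p\geq5$. Let $E\colon y^2=x^3+ax+b$ be an elliptic curve, where $a$ and $b$ are non-zero integers, and let $\psi\colon E[p]\to A[\fp]$ be an isomorphism of $G_\QQ$-modules. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{h:loc} We have $p\nmid c_\ell(A^{-ab})$ for all primes $\ell\neq p$ with $\ell\not\equiv1\pmod4$. If $p\equiv3\pmod 4$ then $A$ and $E$ have good reduction at $p$.
\item\label{h:q} There is a prime $q\nmid6p$ of good reduction for $A$ such that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $q\equiv1\pmod4$, $q\nmid a$ and $v_q(b)\not\equiv0\pmod p$, or
\item $q\equiv1\pmod3$, $q\nmid b$ and $v_q(a)\not\equiv0\pmod p$,
\end{enumerate}
and such that $a_q(A)\not\equiv a_q(E)\pmod{p^2}$.
\end{enumerate}
Then for infinitely many squarefree integers $D$ the group $\Sha(A^D/\QQ)[\fp]$ has a subgroup isomorphic to $(\ZZ/p\ZZ)^2$ which is made visible by $\psi$.
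\end{theorem}

Hypothesis~\ref{h:loc} is of the usual kind in visibility theorems (cf.\ \cite[Theorem~3.1]{AS} and \cite[Theorem~4.1]{FL}). Hypothesis~\ref{h:q} replaces the usual assumptions on the two ranks, and is checked by counting points over a finite field.

When $p=5$ the curve $E$ can be varied until \ref{h:q} holds. This gives a statement in every dimension in which no congruence is assumed.

\begin{theorem}\label{thm:5}
Let $(A,\fp)$ be an RM pair at $5$ such that $G_\QQ\to\GL(A[\fp])$ is surjective and no quadratic twist of $A$ has a Tamagawa number divisible by $5$. Then for infinitely many squarefree $D$ the group $\Sha(A^D/\QQ)$ has a subgroup isomorphic to $(\ZZ/5\ZZ)^2$ which is visible in dimension $\dim A+1$.
\end{theorem}

\begin{question}
Can \ref{h:q} be weakened to the assumption that $\psi$ does not extend to a $G_\QQ$-isomorphism $E[p^2]\cong A[\fp^2]$?
\end{question}

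\subsection{The Cassels--Tate pairing on visible classes}
The failure of $\psi$ to lift modulo $p^2$ is measured by a class $\delta\in H^1(\QQ,\mathfrak{sl}(E[p]))$. Two points of $E$ give two classes in $H^1(-,A)$, and when these are locally trivial their Cassels--Tate pairing is a triple product of $\delta$ with the two Kummer classes. We take the points from a hyperelliptic curve $X\to E\times E$ due to Mestre~\cite{Me}. The product of the Kummer classes in $\Sym^2E[p]$ vanishes on all of $X$, and this turns the pairing into a sum of local terms over a fixed finite set of primes. Modulo $q$ the curve $X$ acquires a component which is the graph of an automorphism of $E_{\FF_q}$ of order $4$ or $3$. This forces the term at $q$ to be non-constant, and weak approximation finishes the proof.

Several ingredients have close antecedents. The dependence of the Cassels--Tate pairing on an extension class is studied by Morgan--Smith~\cite{MS}. Gazaki--Love~\cite{GL} use hyperelliptic curves to produce rational equivalences on abelian surfaces. Our Heisenberg torsor is a mod $p$ analogue of those in quadratic Chabauty~\cite{BD}. The calculation at $q$ is modelled on the boundary calculations of Flach~\cite{Fl92} and Mildenhall~\cite{Mi}, and a higher Chow cycle on $E\times E$ which degenerates along $b=0$ appears in work of Mellit~\cite{Mel}.

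\subsection{Outline of the paper}
Section~\ref{sec:torsor} constructs the torsor on Mestre's curve, and Section~\ref{sec:ct} uses it to compute the Cassels--Tate pairing. The local term at $q$ is treated in Section~\ref{sec:q}. Theorems~\ref{thm:17} and~\ref{thm:main} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:5} in Section~\ref{sec:5}.

\section{A Heisenberg torsor on Mestre's curve}\label{sec:torsor}
Until the end of Section~\ref{sec:proofs} we keep the notation of Theorem~\ref{thm:main}. Put
\[ f(x)=x^3+ax+b,\qquad V=E[p],\qquad W=\Sym^2V. \]
Cup products of $V$-valued classes are taken in $W$, and cohomology of schemes is \'etale cohomology.

Following Mestre, let
\begin{equation}\label{eq:mestre}
x_1(t)=-\frac{b(1+t^2+t^4)}{a(1+t^2)},\qquad x_2(t)=\frac{x_1(t)}{t^2}.
\end{equation}
Then $ax_1+b=t^6(ax_2+b)$, and hence $f(x_1)=t^6f(x_2)$. Let $X/\QQ$ be the smooth projective curve $y^2=f(x_1(t))$. It is geometrically connected, since $f(x_1(t))$ has poles of order $3$ at the roots of $1+t^2$. There are morphisms
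\[ \phi_1,\phi_2\colon X\to E,\qquad \phi_1=(x_1,y),\quad\phi_2=(x_2,y/t^3). \]

Let $U\subset\mathbb A^1$ be the open set on which $f(x_1(t))$ is finite and non-zero. For a field $k\supset\QQ$ and $\tau\in U(k)$, the fibre of $X$ above $\tau$ is the spectrum of an \'etale quadratic $k$-algebra $K_\tau$. We write $Q_\tau\in X(K_\tau)$ for the corresponding point and put $P_i(\tau)=\phi_i(Q_\tau)$. Note that $0\in U$, and that
\begin{equation}\label{eq:zero}
K_0\cong k[z]/(z^2+ab),\qquad x(P_1(0))=-b/a,\qquad P_2(0)=O.
\end{equation}

Let $\kappa\in H^1(E,V)$ be the class of the $V$-torsor $[p]\colon E\to E$, and let $\kappa_i=\phi_i^*\kappa$.

\begin{lemma}\label{lem:cup}
We have $\kappa_1\cup\kappa_2=0$ in $H^2(X,W)$.
\end{lemma}
\begin{proof}
Write $z=\kappa_1\cup\kappa_2$. The involution $\iota\colon(t,y)\mapsto(t,-y)$ negates $\phi_1$ and $\phi_2$, so it fixes $z$. The map $t\colon X\to\PP^1$ is finite and the $\iota$-invariant part of $t_*W$ is $W$. Since $p$ is odd, it follows that $z$ is pulled back from
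\[ H^2(\PP^1_\QQ,W)=H^2(\QQ,W)\oplus H^0(\QQ,W(-1))\cdot c_1(\cO(1)). \]
The automorphism $t\mapsto-t$ acts trivially on this group, so $z$ is fixed by $(t,y)\mapsto(-t,y)$. But this involution fixes $\phi_1$ and negates $\phi_2$. Thus $z=-z$.
\end{proof}

Let $\cH$ be the finite \'etale group scheme $V\times V\times W$ with group law
\[ (v_1,v_2,w)(v_1',v_2',w')=(v_1+v_1',\ v_2+v_2',\ w+w'+v_1\cdot v_2'). \]
It is a central extension of $V\times V$ by $W$. The obstruction to lifting the torsor $(\kappa_1,\kappa_2)$ to $\cH$ is $\kappa_1\cup\kappa_2$, up to sign. By Lemma~\ref{lem:cup} we may therefore fix a lift, that is, a right $\cH$-torsor $T\to X$ whose quotient by $W$ is $(\phi_1,\phi_2)^*([p]\times[p])$.

Let $K\supset\QQ$ be a field and let $Q\in X(K)$. A geometric point of the fibre $T_Q$ determines a cocycle $(\xi_1,\xi_2,\gamma)\colon G_K\to\cH$. Here $\xi_i$ is a Kummer cocycle of $\phi_i(Q)$, and the cocycle condition in the third coordinate reads
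\begin{equation}\label{eq:dgamma}
d\gamma=-\xi_1\cup\xi_2.
\end{equation}
Suppose that $\phi_2(Q)\in pE(K)$, and choose $v\in V$ with $\xi_2=dv$. Translating the geometric point by $(0,-v,0)$ changes the cocycle to $(\xi_1,0,c)$, where
\begin{equation}\label{eq:c}
c=\gamma-\xi_1\cup v.
\end{equation}
By \eqref{eq:dgamma}, $c$ is a cocycle. We call its class in $H^1(K,W)$ a \emph{central class} of $Q$. Thus the central classes are the classes $[c]$ for which $T_Q$ is represented by a cocycle of the form $(\xi_1,0,c)$, and they depend only on the isomorphism class of $T_Q$. For points over \'etale algebras we apply these definitions to each factor.

\section{Computing the Cassels--Tate pairing}\label{sec:ct}
By Definition~\ref{def:rm}, $A[\fp^n]$ is free of rank $2$ over $\ZZ/p^n\ZZ$, and is an orthogonal direct summand of $A[p^n]$ for the Weil pairing attached to $\lambda$. In particular its determinant is the cyclotomic character. Transporting the Weil pairing on $A[\fp]$ by $\psi$ gives a perfect alternating pairing $e\colon V\times V\to\mu_p$. Writing $\mathfrak{sl}(V)$ for the endomorphisms of trace zero, we obtain an equivariant pairing
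\[ \langle\ ,\ \rangle\colon\mathfrak{sl}(V)\times W\to\mu_p,\qquad\langle M,v\cdot v'\rangle=e(Mv,v'). \]

Extend $\psi$ to an isomorphism of abelian groups $\Psi\colon E[p^2]\to A[\fp^2]$. Define $\delta\colon G_\QQ\to\End(V)$ by
\begin{equation}\label{eq:delta}
\sigma\Psi(x)=\Psi(\sigma x)+\psi\big(\delta(\sigma)(p\,\sigma x)\big)\qquad(x\in E[p^2]).
\end{equation}
In other words, after identifying the two groups by $\Psi$, the representations satisfy $\rho_A=(1+p\delta)\rho_E$. Hence $\delta$ is a cocycle. It takes values in $\mathfrak{sl}(V)$ because $\det\rho_A=\det\rho_E$, and it is unramified at the primes $\ell\neq p$ of good reduction for $A$ and $E$. Taking traces gives
\begin{equation}\label{eq:trace}
a_q(A)\equiv a_q(E)+p\tr\big(\delta(\Frob_q)\Frob_q\mid V\big)\pmod{p^2}.
\end{equation}

For $\tau\in U(k)$ let $\eta_i(\tau)\in H^1(K_\tau,A)$ be the image under $\psi$ of the Kummer class of $P_i(\tau)$.

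\begin{defn}
Let $\ell$ be a prime. We say that $\tau\in U(\QQ_\ell)$ is \emph{admissible} if $P_2(\tau)\in pE(K_\tau)$ and $\eta_1(\tau)=0$. In that case we choose a central class $c$ of $Q_\tau$ and put
\[ I_\ell(\tau)=\inv_\ell\big(\delta\cup\Cor_{K_\tau/\QQ_\ell}c\big)\in\tfrac1p\ZZ/\ZZ. \]
\end{defn}

This does not depend on the choice of $c$. Indeed two choices differ by $\xi_1\cup v$ with $v\in H^0(K_\tau,V)$, and $\eta_1(\tau)=0$ implies that $\delta\cup\xi_1$ is a coboundary, by \eqref{eq:omega} below.

Fix a finite set of primes $\Sigma$, containing the divisors of $6pqab$ and the primes of bad reduction for $A$ and $E$, such that $X$ has a smooth proper model over $\ZZ[1/\Sigma]$ to which $T$ extends as a finite \'etale cover. By properness, $T_Q$ is unramified outside $\Sigma$ for every point $Q$ of $X$ over a number field.

\begin{prop}\label{prop:ct}
Let $\tau\in U(\QQ)$ be admissible at every $\ell\in\Sigma$, and suppose that $L=K_\tau$ is a field. Then $\eta_1(\tau)$ and $\eta_2(\tau)$ lie in $\Sha(A/L)$, and their Cassels--Tate pairing with respect to $\lambda$ is
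\[ \pm\sum_{\ell\in\Sigma}I_\ell(\tau). \]
\end{prop}
\begin{proof}
The classes $\eta_i(\tau)$ vanish at the places above $\Sigma$ by admissibility, and at the infinite places because $p$ is odd. At the remaining places they are unramified and $A$ has good reduction, so they vanish by \cite[Proposition~I.3.8]{ADT}.

We use the Weil pairing definition of the Cassels--Tate pairing \cite[Section~12.2]{PS}, which is as follows. Let $\beta_1,\beta_2\in Z^1(L,A[p])$ represent two elements of $\Sha(A/L)$. Choose $s\in C^1(L,A[p^2])$ with $ps=\beta_1$, and $\varepsilon\in C^2(L,\overline L^\times)$ with $d\varepsilon=ds\cup\beta_2$. For each place $w$ choose $y_w\in A(\overline L_w)$ with $d(py_w)=\beta_1$. Then $s-dy_w$ takes values in $A[p]$, and up to sign the pairing is
\begin{equation}\label{eq:ctdef}
\sum_w\inv_w\big((s-dy_w)\cup\beta_2-\varepsilon\big).
\end{equation}

Let $(\xi_1,\xi_2,\gamma)$ be a cocycle representing the fibre of $T$ at $Q_\tau$, and take $\beta_i=\psi\xi_i$. Let $\tilde\xi_1\in Z^1(L,E[p^2])$ be a Kummer cocycle of $P_1(\tau)$ with $p\tilde\xi_1=\xi_1$, and take $s=\Psi\tilde\xi_1$. Since $\tilde\xi_1$ is a cocycle, \eqref{eq:delta} gives
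\[ ds(\sigma,\sigma')=\sigma\Psi\tilde\xi_1(\sigma')-\Psi\sigma\tilde\xi_1(\sigma')=\psi\big(\delta(\sigma)\,\sigma\xi_1(\sigma')\big), \]
that is, $ds=\psi(\delta\cup\xi_1)$. By \eqref{eq:dgamma} we get $ds\cup\beta_2=\delta\cup\xi_1\cup\xi_2=d(\delta\cup\gamma)$. We may therefore take $\varepsilon=\delta\cup\gamma$.

Let $\omega_w\in C^1(L_w,V)$ be such that $\psi\omega_w$ is the projection of $s-dy_w$ to $A[\fp]$. Then
\begin{equation}\label{eq:omega}
d\omega_w=\delta\cup\xi_1,
\end{equation}
and the term at $w$ in \eqref{eq:ctdef} is the invariant of the $\mu_p$-valued cocycle $\omega_w\cup\xi_2-\delta\cup\gamma$.

This invariant is zero if $w$ is infinite. If $w$ is finite and not above $\Sigma$, we may choose $y_w$ over the maximal unramified extension of $L_w$. The cocycle is then inflated from $\widehat\ZZ$, and $H^2(\widehat\ZZ,\mu_p)=0$.

Finally let $w$ lie above $\ell\in\Sigma$, and write $\xi_2=dv$ on $G_{L_w}$. By \eqref{eq:omega} we have $d(\omega_w\cup v)=\delta\cup\xi_1\cup v-\omega_w\cup\xi_2$. Hence
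\[ \omega_w\cup\xi_2-\delta\cup\gamma=-\delta\cup(\gamma-\xi_1\cup v)-d(\omega_w\cup v). \]
By \eqref{eq:c} and the projection formula, the places above $\ell$ contribute $-I_\ell(\tau)$.
\end{proof}

\section{The local term at \texorpdfstring{$q$}{q}}\label{sec:q}
Assume hypothesis~\ref{h:q}. In case (a) put $m=v_q(b)$ and let $u\in\ZZ_q$ be a root of unity of order $4$. In case (b) put $m=v_q(a)$ and let $u\in\ZZ_q$ be a root of unity of order $3$. In both cases $m>0$ and $p\nmid m$. The curve $E$ has good reduction $\overline E$ at $q$, and
\[ \alpha\colon(x,y)\mapsto(\bar u^2x,\bar u^3y) \]
is an automorphism of $\overline E$ over $\FF_q$, of order $4$ or $3$ respectively.

\begin{lemma}\label{lem:trace}
We have $\tr(\delta(\Frob_q)\,\alpha\mid V)\neq0$.
\end{lemma}
\begin{proof}
The Frobenius endomorphism of $\overline E$ commutes with $\alpha$. It therefore lies in $\ZZ[\alpha]$, which is the maximal order of $\QQ(\alpha)$. Write it as $n+n'\alpha$. Since $\delta$ has trace zero, \eqref{eq:trace} becomes
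\[ a_q(A)-a_q(E)\equiv p\,n'\tr(\delta(\Frob_q)\alpha)\pmod{p^2}, \]
and the left-hand side is non-zero by hypothesis.
\end{proof}

\begin{prop}\label{prop:q}
Let $\tau\in\ZZ_q$ satisfy $\tau\neq u$ and $\tau\equiv u\pmod{q^{m+1}}$. Then $0$ and $\tau$ are admissible at $q$, and $I_q(\tau)\neq I_q(0)$.
\end{prop}

The proof takes place on a model of $X$. Let $F$ be the completion of the maximal unramified extension of $\QQ_q$, let $\Lambda$ be its ring of integers, and let $\cE/\Lambda$ be the smooth model of $E$. Over $\Lambda$ the group schemes $V$, $W$, $\cH$ and $\mu_p$ are constant, and we fix an identification $\mu_p=\ZZ/p\ZZ$. For a finite extension $F'/F$ the normalised valuation gives an isomorphism
\[ \partial\colon H^1(F',W)=F'^\times\otimes W\to W, \]
and these maps commute with corestriction.

By resolution of singularities for arithmetic surfaces there is a regular projective model $\cX/\Lambda$ of $X_F$ on which $\phi_1$ and $\phi_2$ extend to morphisms $\cX\to\cE$. Since $[p]$ is \'etale on $\cE$, the classes $\kappa_i$ extend to $\cX$. For an irreducible component $C$ of the special fibre $\cX_s$, with normalisation $\widetilde C$, put
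\[ h(C)=(\kappa_1\cup\kappa_2)|_{\widetilde C}\in H^2(\widetilde C,W)=W. \]

\begin{lemma}\label{lem:boundary}
Let $\tau\in U(\QQ_q)$ be non-zero with $P_2(\tau)\in pE(K_\tau)$, and let $c_\tau$ and $c_0$ be central classes of $Q_\tau$ and $Q_0$. Put $g=(t-\tau)/t$. Then
\[ \partial\big((\Cor c_\tau-\Cor c_0)|_F\big)=\pm\sum_C\ord_C(g)\,h(C). \]
\end{lemma}
\begin{proof}
The lifts of the torsor $(\kappa_1,\kappa_2)$ to $\cH$ form a $W$-gerbe on $\cX$ with class $\pm\kappa_1\cup\kappa_2$, and $T$ trivialises this gerbe on the generic fibre. The gerbe and its trivialisation define a class with supports
\[ z_T\in H^2_{\cX_s}(\cX,W) \]
whose image in $H^2(\cX,W)$ is $\pm\kappa_1\cup\kappa_2$.

Since $\cX$ is regular, $\operatorname{Pic}\cX\to\operatorname{Pic}X_F$ is surjective and $\operatorname{Br}\cX\to\operatorname{Br}X_F$ is injective. Thus $H^2_{\cX_s}(\cX,\mathbb G_m)=0$. The group $H^1_{\cX_s}(\cX,\mathbb G_m)$ is the group of vertical divisors. The Kummer sequence now shows that
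\[ z_T=\sum_Cr_C\cl(C) \]
for some $r_C\in W$. Forgetting supports and restricting to a component $C'$ gives
\begin{equation}\label{eq:vertical}
h(C')=\pm\sum_Cr_C\,(C\cdot C').
\end{equation}

Let $Q$ be a closed point of $X_F$ above $t=\tau$ or $t=0$. Let $F'$ be its residue field, $\Lambda'$ the ring of integers of $F'$, and $\overline Q\subset\cX$ its closure. Pull $z_T$ back along $\Spec\Lambda'\to\cX$. The torsor $(\kappa_1,\kappa_2)$ is trivial over the strictly henselian ring $\Lambda'$, so it has a trivial lift there. The lift $T_Q$ over $F'$ is given by a cocycle $(0,0,c_Q)$, where $c_Q$ is the restriction to $F'$ of $c_\tau$ or $c_0$. The pullback of $z_T$ is therefore the image of $\pm c_Q$ under the boundary isomorphism from $H^1(F',W)$ to the cohomology of $\Lambda'$ with support in the closed point. Comparing with the pullbacks of the classes $\cl(C)$ gives
\begin{equation}\label{eq:horizontal}
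\partial c_Q=\pm\sum_Cr_C\,(C\cdot\overline Q).
\end{equation}
The signs in \eqref{eq:vertical} and \eqref{eq:horizontal} depend only on conventions, and not on $C'$ or $Q$.

As $X\to\PP^1$ is \'etale above $\tau$ and $0$, the divisor of $g$ on $\cX$ is
\[ \sum_{t(Q)=\tau}\overline Q-\sum_{t(Q)=0}\overline Q+\sum_{C'}\ord_{C'}(g)\,C'. \]
Its intersection number with each $C$ is zero. Multiplying by $r_C$, summing over $C$, and applying \eqref{eq:vertical} and \eqref{eq:horizontal} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:component}
Let $\tau$ be as in Proposition~\ref{prop:q} and put $g=(t-\tau)/t$. There is a basis $v,v'$ of $V$ such that
\[ \sum_C\ord_C(g)\,h(C)=m\,(\alpha v\cdot v'-\alpha v'\cdot v). \]
\end{lemma}
\begin{proof}
If $\phi_1$ or $\phi_2$ is constant on $C$ then $h(C)=0$. So we need only consider components on which both are non-constant.

View the function field $F(X)$ as an extension of $F(E)$ through $\phi_2$. This extension has degree $4$, the degree of $x_2(t)$. It is generated by $t$, which by \eqref{eq:mestre} is a root of
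\[ \Phi(Y)=ax_2Y^2(1+Y^2)+b(1+Y^2+Y^4). \]
Let $\nu$ be the valuation of $F(E)$ defined by the special fibre of $\cE$. Since $\cX$ is normal and $\phi_2\colon\cX\to\cE$ is proper, the components on which $\phi_2$ is non-constant correspond bijectively to the extensions of $\nu$ to $F(X)$. The polynomial $\Phi$ is $\nu$-integral and its leading coefficient $ax_2+b$ is a unit. Its reduction is a non-zero multiple of
\[ Y^2(1+Y^2)\ \text{ in case (a)},\qquad 1+Y^2+Y^4\ \text{ in case (b)}. \]
Hence on each such component $t$ reduces to a root $\bar t$ of this polynomial.

If $\bar t=0$ then $x_1=t^2x_2$ reduces to $0$, so $\phi_1$ is constant on $C$. If $\bar t\neq0,\bar u$ then $t$ and $t-\tau$ are units, so $\ord_C(g)=0$. It remains to consider $\bar t=\bar u$.

In both cases $\bar u$ is a simple root of the reduction of $\Phi$. By Hensel's lemma there is exactly one extension of $\nu$ with $\bar t=\bar u$, and it has ramification index and residue degree $1$. The corresponding component $C_u$ thus has multiplicity $1$ in $\cX_s$, and $\phi_2$ induces an isomorphism from $\widetilde C_u$ to $\overline E_{\overline\FF_q}$. On this component we have $\phi_1=\alpha\circ\phi_2$.

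Consider the identity
\[ ax_2t^2(1+t^2)=-b(1+t^2+t^4). \]
In case (a), the functions $a$, $x_2$, $t$, $t+u$ and $1+t^2+t^4$ are units at $C_u$. In case (b), the functions $b$, $x_2$, $t$, $1+t^2$ and $(1+t^2+t^4)/(t-u)$ are units at $C_u$. In either case $\ord_{C_u}(t-u)=m$. Since $v_q(\tau-u)>m$, we conclude that $\ord_{C_u}(g)=m$.

Finally, on $\overline E_{\overline\FF_q}$ the class $\kappa$ is the tautological element of $H^1(\overline E_{\overline\FF_q},\ZZ/p\ZZ)\otimes V$. By Poincar\'e duality its square in $V\otimes V$ is a non-zero alternating tensor, say $v\otimes v'-v'\otimes v$. As $\alpha^*\kappa$ is obtained from $\kappa$ by applying $\alpha$ to the coefficients, we get $h(C_u)=\alpha v\cdot v'-\alpha v'\cdot v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:q}]
In case (a) we have $v_q(1+\tau^2)>m$, so $x_1(\tau)$ and $x_2(\tau)$ have negative valuation. Thus $\tau\in U(\QQ_q)$ and $P_2(\tau)$ reduces to $O$. In case (b) we have $v_q(1+\tau^2+\tau^4)>m$, so $x_1(\tau)$ and $x_2(\tau)$ have positive valuation. Thus $\tau\in U(\QQ_q)$ and $P_2(\tau)$ reduces to a point of order $3$ on $y^2=x^3+\bar b$. Since $p\nmid3q$, in both cases $P_2(\tau)\in pE(K_\tau)$. Also $P_2(0)=O$. The classes $\eta_1(\tau)$ and $\eta_1(0)$ vanish because $A$ and $E$ have good reduction at $q$. So $\tau$ and $0$ are admissible.

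The class $\delta$ and the module $W$ are unramified at $q$. By the usual formula for the local Tate pairing, a class $c\in H^1(\QQ_q,W)$ satisfies $\inv_q(\delta\cup c)=0$ if and only if $\langle M,\partial(c|_F)\rangle=0$, where $M=\delta(\Frob_q)$. Take $c=\Cor c_\tau-\Cor c_0$. Lemmas~\ref{lem:boundary} and~\ref{lem:component} give
\[ \langle M,\partial(c|_F)\rangle=\pm m\big(e(M\alpha v,v')+e(v,M\alpha v')\big)=\pm m\tr(M\alpha)\,e(v,v'). \]
This is non-zero by Lemma~\ref{lem:trace} and because $p\nmid m$.
\end{proof}

\section{Proofs of \texorpdfstring{Theorems~\ref{thm:17} and~\ref{thm:main}}{the main theorems}}\label{sec:proofs}
We first find admissible parameters at the other primes.

\begin{lemma}\label{lem:unram}
For every prime $\ell\neq p$, the Kummer class of the point $P_1(0)\in E^{-ab}(\QQ)$ in $H^1(\QQ,E^{-ab}[p])$ is unramified at $\ell$.
\end{lemma}
\begin{proof}
We may pass to an extension of $\QQ_\ell$ of degree coprime to $p$. Since $p\geq5$, we may thus assume that $-ab$ is a square and that $E$ has good or split multiplicative reduction. The first case is clear.

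In the second case $E$ is isomorphic to a Tate curve $y^2+xy=x^3+a_4x+a_6$. In the coordinate $x+1/12$ this has a short Weierstrass equation with coefficients $-E_4/48$ and $E_6/864$, where the Eisenstein series $E_4$ and $E_6$ are congruent to $1$ modulo the Tate parameter. Isomorphisms of short Weierstrass equations scale $-b/a$ in the same way as the first coordinate. So by \eqref{eq:zero} our point has coordinate
\[ x=\frac{E_6}{18E_4}-\frac1{12}=\frac{2E_6-3E_4}{36E_4} \]
on the Tate curve. The numerator is a unit, so the point does not reduce to the node $(0,0)$. It lies in the identity component of the N\'eron model, and hence is divisible by $p$ over the maximal unramified extension.
\end{proof}

\begin{lemma}\label{lem:adm}
Under hypothesis~\ref{h:loc}, every prime $\ell$ has an admissible $\tau_\ell\in U(\QQ_\ell)$. The set of admissible parameters is open, and $I_\ell$ is locally constant on it.
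\end{lemma}
\begin{proof}
The second statement holds because $T\to X\to\PP^1$ is finite \'etale over $U$. Thus the isomorphism class of the pair consisting of $K_\tau$ and the torsor $T_{Q_\tau}$ is a locally constant function of $\tau\in U(\QQ_\ell)$, and this pair determines both admissibility and $I_\ell(\tau)$.

Suppose that $\ell\equiv1\pmod4$ and let $\tau$ tend to $\sqrt{-1}\in\QQ_\ell$. Then $x_1(\tau)$ and $x_2(\tau)$ tend to infinity, and $K_\tau$ runs through finitely many isomorphism classes. So eventually both $P_i(\tau)$ lie in $pE(K_\tau)$, and $\tau$ is admissible.

For the other primes we take $\tau_\ell=0$. As $P_2(0)=O$, we need only show that $\eta_1(0)=0$. If $\ell\neq p$ then, by Lemma~\ref{lem:unram}, $\eta_1(0)$ is the restriction of an unramified class in $H^1(\QQ_\ell,A^{-ab})[p]$. The unramified subgroup of $H^1(\QQ_\ell,A^{-ab})$ has order $c_\ell(A^{-ab})$ by \cite[Proposition~I.3.8]{ADT}, so this class is zero.

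If $\ell=p$ then $A$ and $E$ extend to abelian schemes over the ring of integers $R$ of $K_0$. The ramification index is at most $2<p-1$, so $\psi$ extends to an isomorphism of finite flat group schemes over $R$ by \cite[Corollaire~3.3.6]{Ra}. The Kummer class of $P_1(0)$ comes from flat cohomology over $R$. Hence $\eta_1(0)$ comes from $H^1(R,A)$, which vanishes by the theorems of Lang and Hensel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Lemma~\ref{lem:adm} to choose an admissible $\tau_\ell$ for each $\ell\in\Sigma\setminus\{q\}$. By Proposition~\ref{prop:q} the function $I_q$ takes at least two values, so we may choose an admissible $\tau_q$ with
\[ \sum_{\ell\in\Sigma}I_\ell(\tau_\ell)\neq0. \]

Let $r\notin\Sigma$ be any prime with $r\equiv1\pmod 4$. By weak approximation and Lemma~\ref{lem:adm} there is $\tau\in U(\QQ)$ with $v_r(1+\tau^2)=1$ which, for all $\ell\in\Sigma$, is admissible and satisfies $I_\ell(\tau)=I_\ell(\tau_\ell)$. Then $v_r(f(x_1(\tau)))=-3$. So $L=K_\tau$ is a field $\QQ(\sqrt D)$, with $D$ squarefree and divisible by $r$.

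By Proposition~\ref{prop:ct} the classes $\eta_1(\tau),\eta_2(\tau)\in\Sha(A/L)[\fp]$ have non-zero Cassels--Tate pairing. This pairing is antisymmetric \cite{Fl90}, and hence alternating on classes of odd order. The two classes therefore generate a group $(\ZZ/p\ZZ)^2$.

The points $P_i(\tau)$ are negated by the non-trivial automorphism of $L$, so they are rational points of $E^D$. Applying $\psi$ to their Kummer classes gives classes in $H^1(\QQ,A^D)[\fp]$ which restrict to $\eta_i(\tau)$. These are independent, and they are everywhere locally trivial because $p$ is coprime to $[L:\QQ]$. The two maps $E^D[p]\to Z^D$, through $A^D$ and through $E^D$, differ by a sign, and Kummer classes vanish in $H^1(\QQ,E^D)$. So both classes are made visible by $\psi$. As $r$ may be arbitrarily large, we obtain infinitely many $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:17}]
Cremona found that $A[17]\cong E[17]$, where $E$ is the curve
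\[ y^2+xy=x^3+8124402x-11887136703 \]
of conductor $47775$. See \cite[Sections~1 and~2]{F17} for a proof. The curve $E$ has the short Weierstrass equation with
\[ a=27\cdot389971295,\qquad b=-54\cdot61\cdot168378214235. \]

The $j$-invariant of $A$ is $-385^3/(3^5\cdot5^2\cdot7^2)$, which has denominator $3^5$. All Tamagawa numbers of all quadratic twists of $A$ are therefore at most $5$. As $17\equiv1\pmod4$, hypothesis~\ref{h:loc} holds.

For \ref{h:q} take $q=61\equiv1\pmod4$. We have $a\equiv20\pmod{61}$, and $v_{61}(b)=1$ since $168378214235\equiv1\pmod{61}$. The reductions of $E$ and $A$ are isomorphic to
\[ y^2=x^3+20x\qquad\text{and}\qquad y^2=x^3+36x+49, \]
which have $52$ and $69$ points over $\FF_{61}$ respectively. Hence $a_{61}(E)=10$ and $a_{61}(A)=-7$. These are not congruent modulo $17^2$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{The case \texorpdfstring{$p=5$}{p=5}}\label{sec:5}

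\begin{proof}[Proof of Theorem~\ref{thm:5}]
Let $E_0$ be the curve $y^2=x^3-x$, which has $a_{13}(E_0)=6$. It has complex multiplication, so $N=\QQ(E_0[100])$ is solvable over $\QQ$. By \cite[Chapter~IV, \S3.4, Lemma~3]{Se} the image of $G_\QQ$ in $\GL(A[\fp^2])$ contains $\SL_2(\ZZ/25\ZZ)$. This group is perfect, so it is also contained in the image of $G_N$. Hence some $\sigma\in G_\QQ$ restricts to a Frobenius at $13$ on $N$ and has trace $11$ on $A[\fp^2]$. By the Chebotarev density theorem there is a prime $q\equiv13\pmod{100}$ of good reduction for $A$ with
\[ a_q(E_0)\equiv6\pmod{25},\qquad a_q(A)\equiv11\pmod{25}. \]

Let $E_q/\QQ_q$ be the curve $y^2=x^3-x+q$, which has the same reduction as $E_0$. The $G_{\QQ_q}$-modules $E_q[5]$ and $A[\fp]$ are unramified, and on each of them Frobenius has the distinct eigenvalues $2,4\in\FF_5$. They are therefore isomorphic. After rescaling one eigenline, the isomorphism respects the Weil pairings.

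Let $Y/\QQ$ be the fine moduli space of elliptic curves $E$ equipped with an isomorphism $E[5]\cong A[\fp]$ respecting the Weil pairings. By Shepherd-Barron--Taylor \cite[Lemma~1.1]{SBT}, $Y$ is an open subset of $\PP^1_\QQ$. Approximate the point of $Y(\QQ_q)$ given by $E_q$ by a rational point. We obtain $E/\QQ$ with $E[5]\cong A[\fp]$, having an equation $y^2=x^3+ax+b$ with $a,b\in\ZZ$, $a\equiv-1\pmod q$ and $v_q(b)=1$. Then $a_q(E)=a_q(E_0)\not\equiv a_q(A)\pmod{25}$, so \ref{h:q} holds. Hypothesis~\ref{h:loc} holds by assumption, and Theorem~\ref{thm:main} gives the result.
\end{proof}

\end{document}
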